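\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\skein}{\mathcal{S}}
\newcommand{\KhR}{\mathrm{KhR}}
\newcommand{\Kh}{\mathrm{Kh}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\tr}{tr}

\title{Negative twists, $p$-covers, and the uncomputability of the skein lasagna module}
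\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Khovanov skein lasagna module of Morrison--Walker--Wedrich is not computable. Over $\Z$, and over every field, no algorithm decides from a Kirby diagram whether the module of a compact oriented $4$-manifold is zero. The same holds for its summand in tridegree $(0,0,0)$. The proof rests on a nonvanishing theorem for certain surgeries on circles. We obtain it from degree bounds given by categorified projectors, a trace along $S^1\times S^2$, and descent along covers whose deck group is a $p$-group.
\end{abstract}

\section{Introduction}

Khovanov homology is computed from a link diagram by a finite procedure, which is a large part of its appeal as a source of information about dimension four. The \emph{skein lasagna module} $\skein_0^2(W;L)$ of Morrison--Walker--Wedrich \cite{MWW} extends it to links $L$ in the boundary of any compact oriented smooth $4$-manifold $W$. Ren--Willis \cite{RW} showed that this extension distinguishes exotic smooth structures.

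A basic question is whether the extension is still computable. Manolescu--Neithalath \cite{MN} and Manolescu--Walker--Wedrich \cite{MWWh} express it, starting from a handle decomposition, in terms of the Khovanov homology of links in $S^3$. Their formulas are quotients of infinite direct sums, so they do not give an algorithm even in a single degree. They have been evaluated for special manifolds \cite{MN,MWWh,RW,SZ}. The difficulty of working with $1$-handles also led to a variant of the invariant that is computable on $1$-handlebodies \cite{RSWWZ,MS}. For comparison, the mod $2$ Ozsv\'ath--Szab\'o invariants of closed $4$-manifolds are computable by work of Manolescu--Ozsv\'ath--Thurston \cite{MOT}.

In this paper, we answer the question in the negative. Throughout, $4$-manifolds are smooth, compact and oriented, and $R$ is either $\Z$ or a field. We write $\skein(W;R)$ for $\skein_0^2(W;\emptyset)$ with coefficients in $R$. It is graded by triples $(h,q,\alpha)\in\Z\times\Z\times H_2(W;\Z)$, and the class $[\emptyset]$ of the empty filling has tridegree $(0,0,0)$.

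\begin{theorem}\label{thm:main}
Fix $R$. No algorithm takes as input a Kirby diagram of a $4$-manifold $W$ and decides whether $\skein(W;R)=0$. Likewise, no algorithm decides whether the summand of $\skein(W;R)$ in tridegree $(0,0,0)$ is zero, or whether $[\emptyset]=0$.
\end{theorem}

The problem is already undecidable for surgeries on circles in one fixed manifold. Recall that disjoint sets $\cA,\cB\subset\N$ are \emph{recursively inseparable} if no recursive set contains $\cA$ and is disjoint from $\cB$.

\begin{theorem}\label{thm:family}
There are a connected $4$-manifold $Y$ built from handles of index at most $2$, a computable sequence of elements $c_n\in\pi_1(Y)$, and recursively enumerable, recursively inseparable sets $\cA,\cB\subset\N$ with the following property. Let $Y_n$ be obtained by surgery on a circle representing $c_n$, with either framing. Then for every $R$:
\begin{enumerate}
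\item if $n\in\cA$, then $\skein(Y_n;R)=0$;
\item if $n\in\cB$, then $[\emptyset]\neq0$ in $\skein(Y_n;R)$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:zfc}
If $\mathrm{ZFC}$ is consistent, there is a Kirby diagram of a $4$-manifold $W$ for which $\mathrm{ZFC}$ neither proves nor refutes that $\skein(W;\Q)=0$.
\end{corollary}

The use of surgery on circles to encode group theory goes back to Markov \cite{Markov}. Dunfield--Kegel--Li--Ren \cite{DKLR} recently deduced from the unrecognizability of $\#^k(S^2\times S^2)$ that certain trisection invariants are uncomputable. For skein lasagna modules, half of such an argument is available. Surgery on a null-homotopic circle splits off an $S^2$-bundle over $S^2$, and this kills the module by the vanishing theorems of Sullivan--Zhang \cite{SZ} and Ren--Willis \cite{RW}. The difficulty is to prove nonvanishing for other circles. These circles have to be null-homologous, so the surgered manifolds have $b_2^+>0$ as well as complicated fundamental groups. The nonvanishing criteria of \cite{RW} do not apply to them. Our main technical result is the following.

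\begin{theorem}\label{thm:surgery}
For every finitely presented group $G$ there is a connected $4$-manifold $N$ with $\pi_1(N)=G$, built from handles of index at most $2$, with the following property. Let
\[
Y=N\,\natural\,(S^1\times B^3)\,\natural\,(S^1\times B^3),\qquad \pi_1(Y)=G*\langle s,t\rangle .
\]
For $w\in G$, let $Y_w$ be obtained by surgery, with either framing, on a circle representing the commutator $[[w,s],t]$.
\begin{enumerate}
\item If $w=1$, then $\skein(Y_w;R)=0$ for every $R$.
\item If $w$ has nontrivial image under a homomorphism from $G$ to a finite $p$-group, then $[\emptyset]\neq0$ in $\skein(Y_w;\F_p)$.
\end{enumerate}
\end{theorem}

We prove part (2) by constructing a linear functional in three steps.

First, we give the $2$-handles of $N$ sufficiently negative framings, and show that every finite regular cover of $N$ carries a functional that is invariant under deck transformations (Proposition \ref{prop:covers}). The closest earlier result is the diagrammatic criterion of Ren--Willis \cite[Section 5.4]{RW} for handlebodies without $1$-handles. Our criterion allows $1$-handles, and one choice of framings works for all covers at once. To prove it we insert categorified projectors into the cables of the Manolescu--Neithalath formula, a technique also used in \cite{SZ}.

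Second, a suitable $p$-cover of $Y_w$ embeds in a manifold obtained by gluing a simpler manifold to itself along pairs of circles. Because $w$ survives in the deck group, each of these circles has a dual $3$-sphere. We show that functionals persist under such gluings (Proposition \ref{prop:trace}).

Third, in characteristic $p$ an invariant functional on a $p$-cover descends to the base (Proposition \ref{prop:descent}).

To reach characteristic zero, we apply Theorem \ref{thm:surgery} to words that survive in finite $p$-groups for all primes $p$.

\begin{remark}
The manifolds $Y_n$ have nonempty boundary and infinite fundamental group. Our results do not decide whether the module is computable for closed manifolds, or for simply connected ones. They also do not concern the variant defined in \cite{RSWWZ}.
\end{remark}

\subsection{Organization}

Section \ref{sec:algebra} constructs the group $G$. Section \ref{sec:projectors} fixes conventions for link homology and proves degree bounds for negative twists. Section \ref{sec:background} recalls what we need about skein lasagna modules. Section \ref{sec:functionals} carries out the three steps above, and Section \ref{sec:main} proves the main results.

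\section{Group-theoretic preliminaries}\label{sec:algebra}

Our convention is $[a,b]=aba^{-1}b^{-1}$. The goal of this section is the following statement.

\begin{proposition}\label{prop:group}
There are a finitely presented group $G$, a computable sequence of words $w_n$ in its generators, and recursively enumerable, recursively inseparable sets $\cA,\cB\subset\N$ such that:
\begin{enumerate}
\item if $n\in\cA$, then $w_n=1$ in $G$;
\item if $n\in\cB$, then for every prime $p$ the element $w_n$ has nontrivial image in a finite $p$-group quotient of $G$.
\end{enumerate}
\end{proposition}

Results of this type are due to Slobodskoi \cite{Slo} for finite groups and to Kharlampovich \cite{Kha} for finite nilpotent groups; see also \cite[Section 2]{BW}. We include a proof because we need the same words to work for all primes. It combines Post's simulation of Turing machines \cite{Post} with a nonunital version of the finite presentation of Steinberg groups due to Krsti\'c--McCool \cite{KM}.

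\subsection{A rewriting system}

Fix recursively enumerable, recursively inseparable sets $\cA,\cB$ (see \cite{Rogers}). Fix a deterministic Turing machine with initial state $q_0$, blank symbol $\square$, and halting states $q_\cA,q_\cB$. We require that on input $1^n$ it halts in $q_\cA$ if $n\in\cA$ and in $q_\cB$ if $n\in\cB$.

Let $\Omega$ consist of the tape symbols, the states, and two end markers $\triangleright,\triangleleft$. Let $\Omega^+$ be the set of nonempty words in $\Omega$. A \emph{configuration} is a word $\triangleright uqv\triangleleft$, where $q$ is a state and $u,v$ are possibly empty words in the tape symbols. We introduce the following rules for each nonhalting state $q$.
\begin{itemize}
\item If on reading $a$ the machine writes $b$, enters $q'$ and moves right, the rule is $qa\to bq'$.
\item If it instead moves left, the rules are $\triangleright qa\to\triangleright q'\square b$ and $cqa\to q'cb$ for all tape symbols $c$.
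\item We also have the rule $q\triangleleft\to q\square\triangleleft$.
\end{itemize}
Call two words \emph{equivalent} if they are related by applying rules to subwords, in either direction. Put $u_n=\triangleright q_01^n\triangleleft$. If $n\in\cA$, then $u_n$ is equivalent to a word containing $q_\cA$.

\begin{lemma}\label{lem:algebra}
Let $n\in\cB$ and let $p$ be a prime. There are a finite-dimensional nilpotent $\F_p$-algebra $A$ and a multiplicative map $\varphi\colon\Omega^+\to A$, constant on equivalence classes, with $\varphi(q_\cA)=0$ and $\varphi(u_n)\ne0$.
\end{lemma}

\begin{proof}
Applying a rule in either direction to a configuration gives a configuration. At most one rule applies forwards to a configuration, and none applies to a halting one. Let $u$ be the halting configuration reached from $u_n$. The property of leading to $u$ is then preserved by both forward and backward steps, so every word equivalent to $u_n$ leads to $u$. No rule decreases length. Hence these words have length at most $|u|$, and none of them contains $q_\cA$.

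The equivalence classes form a semigroup. Let $\Phi$ be the finite set of classes of subwords of words equivalent to $u_n$. Its complement is an ideal. Let $A$ be the quotient of the semigroup algebra by the span of this ideal. It has basis $\Phi$, which contains the class of $u_n$ but not that of $q_\cA$. Every word longer than $u$ is zero in $A$, so $A$ is nilpotent.
\end{proof}

\subsection{Steinberg relations}

Let $\mathrm{St}$ be the group with generators $x_{ij}(u)$, for distinct $i,j\in\{1,\dots,5\}$ and $u\in\Omega^+$, and relations
\begin{align}
[x_{ij}(u),x_{jk}(v)]&=x_{ik}(uv) &&(i,j,k\text{ distinct}),\label{eq:st1}\\
[x_{ij}(u),x_{kl}(v)]&=1 &&(j\ne k,\ i\ne l).\label{eq:st2}
\end{align}

\begin{lemma}\label{lem:steinberg}
The group $\mathrm{St}$ is finitely presented.
\end{lemma}

\begin{proof}
Let $\mathrm{St}_d$ be defined by the generators with $|u|\le d$ and the relations involving only these. It suffices to show that $\mathrm{St}_d\to\mathrm{St}_{d+1}$ is an isomorphism for $d\ge2$. For this we define elements $x_{ik}(z)\in\mathrm{St}_d$ for $|z|=d+1$ and verify the relations of $\mathrm{St}_{d+1}$.

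Fix $i,k,z$. For $j\notin\{i,k\}$ and $1\le r\le d$, write $z=uv$ with $|u|=r$ and put $f(j,r)=[x_{ij}(u),x_{jk}(v)]$. Suppose that $z=u_1u_2u_3$ with nonempty factors, and that $i,j,l,k$ are distinct. Set
\[
a=x_{ij}(u_1),\quad b=x_{jl}(u_2),\quad c=x_{lk}(u_3),
\]
\[
y=[a,b]=x_{il}(u_1u_2),\quad y'=[b,c]=x_{jk}(u_2u_3).
\]
By \eqref{eq:st2}, $a$ commutes with $c$, and $y'$ commutes with $y$ and $c$. Therefore
\[
ay'a^{-1}=[yb,c]=y[b,c]y^{-1}[y,c]=y'[y,c],
\]
and so $[a,y']=[y,c]$. This says that $f(j,r)=f(l,r')$ whenever $j\ne l$ and $r\ne r'$. There are three choices of $j$ and at least two choices of $r$, so $f$ is constant. Define $x_{ik}(z)$ to be its value. Then \eqref{eq:st1} holds for $|uv|\le d+1$.

We prove \eqref{eq:st2} for $|u|,|v|\le d+1$ by induction on $|u|+|v|$. By symmetry we may assume $|u|=d+1$. Write $u=u'u''$ with nonempty factors and choose $m\notin\{i,j,k,l\}$. By induction $x_{kl}(v)$ commutes with $x_{im}(u')$ and $x_{mj}(u'')$, and hence with their commutator $x_{ij}(u)$.
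\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:group}]
Let $G$ be the quotient of $\mathrm{St}$ by the relations $x_{ij}(q_\cA)=1$ and $x_{ij}(u)=x_{ij}(v)$, for all $i\neq j$ and all rules $u\to v$. It is finitely presented by Lemma \ref{lem:steinberg}. Let $w_n=x_{12}(u_n)$, written by means of \eqref{eq:st1} as an iterated commutator of generators of length one.

By \eqref{eq:st1}, the element $x_{ij}(z)\in G$ depends only on the equivalence class of $z$, and it is trivial if $z$ contains $q_\cA$. This proves (1). For (2), take $A$ and $\varphi$ from Lemma \ref{lem:algebra}. The elementary matrices $1+\varphi(u)E_{ij}$ satisfy the relations of $G$. They lie in the finite $p$-group $1+M_5(A)$, and the image of $w_n$ is nontrivial.
\end{proof}

\section{Khovanov--Rozansky homology, categorified projectors, and negative twists}\label{sec:projectors}

\subsection{Conventions}

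We write $\KhR(L)$ for the $\mathfrak{gl}_2$ homology of a framed oriented link, as in \cite{MWW,RW}. It is related to ordinary Khovanov homology by
\begin{equation}\label{eq:conv}
\KhR^{h,q}(L)\cong\Kh^{h,-q-\mathrm{wr}(L)}(\overline L),
\end{equation}
where $\overline L$ is the mirror and $\mathrm{wr}(L)$ is the writhe of a blackboard-framed diagram. It can be computed in Bar-Natan's dotted cobordism category \cite{BN}, and the two sets of cobordism maps agree up to sign \cite{BHPW}.

In this section we work over $\Z$ and ignore the quantum grading. To an unoriented tangle diagram we assign its Bar-Natan complex, with each crossing placed in homological degrees $\pm\frac12$. Let $\one_n$ be the identity tangle and let $e_\nu$ be the Temperley--Lieb generators. The complex of a negative braid generator is $\one_n\to e_\nu$, with $\one_n$ in degree $-\frac12$. With this normalization the complex is invariant under framed isotopy up to homotopy equivalence, and a negative curl shifts it by $-\frac12$. For an oriented link diagram of writhe zero, its homology is $\KhR$ with the usual homological grading.

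The \emph{through-degree} $\tau(a)$ of a flat $(n,n)$-tangle $a$ is the number of its arcs that join the bottom to the top. We let $\theta_n$ be the blackboard $n$-cable of a negative curl. It is framed isotopic to the negative full twist with one negative curl on each strand.

\subsection{Categorified projectors}

\begin{theorem}[\cite{CK,RozP}; see also \cite{Hog}]\label{thm:projector}
There is a complex $P_n=(\cdots\to P_n^{-2}\to P_n^{-1}\to P_n^0)$ in Bar-Natan's category such that $P_n^0=\one_n$, every other term is a finite sum of flat tangles of through-degree less than $n$, and $e_\nu P_n\simeq0$ for all $\nu$.
\end{theorem}

It follows that a negative braid generator acts on $P_n$ as a shift by $-\frac12$. The full twist has $n(n-1)$ crossings, and $\theta_n$ has $n$ further curls. Hence
\begin{equation}\label{eq:absorb}
\theta_n^mP_n\simeq P_n\text{ shifted in homological degree by }-mn^2/2 .
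\end{equation}

\subsection{Degree bounds for negative twists}

For a complex $C$ of abelian groups, let $\tp C=\sup\{h: H^h(C)\ne0\}$. Let $E$ be a link diagram containing an empty box with $n$ endpoints at the bottom and $n$ at the top. For a tangle, or a bounded above complex $C$ of flat tangles, let $E[C]$ be the complex of abelian groups obtained by inserting $C$ in the box. Filtering by the degree in $C$ shows that
\begin{equation}\label{eq:filter}
\tp E[C]\le\sup_i\big(i+\tp E[C^i]\big).
\end{equation}
The next lemma is a form of the estimates for twists found by Rozansky \cite{RozS} and Willis \cite{Wil}.

\begin{lemma}\label{lem:onebox}
Let $n$ be even and $m\ge0$. Suppose that $\tp E[a]\le d(\tau(a))$ for all flat tangles $a$, where $d$ is nondecreasing. For even $j\le n$ put
\[
\delta(j)=\max\{d(i)-mi^2/2 : 0\le i\le j,\ i\text{ even}\}.
\]
\begin{enumerate}
\item We have $\tp E[\theta_n^ma]\le\delta(\tau(a))$ for all flat $a$. In particular $\tp E[\theta_n^m]\le\delta(n)$.
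\item If $n>0$, $\delta(n)\le0$ and $d(n)-mn^2/2<0$, then the saddles $e_\nu\to\one_n$ induce a surjection
\[
\bigoplus_{\nu}H^0(E[\theta_n^me_\nu])\longrightarrow H^0(E[\theta_n^m]).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We induct on $j=\tau(a)$. Closed components of $a$ do not affect $\tp$, so we may write $a=b\,\one_j\,b'$, where $b$ consists of cups and through strands, and $b'$ of caps and through strands. There is a short exact sequence
\begin{equation}\label{eq:ses}
0\to E[\theta_n^ma]\to E[\theta_n^m\,bP_jb']\to E[\theta_n^m\,b(P_j/\one_j)b']\to0 .
\end{equation}
The tangles $\theta_n^mb$ and $b\theta_j^m$ are framed isotopic. By \eqref{eq:absorb} and \eqref{eq:filter}, the middle term has $\tp\le d(j)-mj^2/2$. The last term is zero if $j=0$. Otherwise it has $\tp\le\delta(j-2)-1$, by induction and \eqref{eq:filter}. The long exact sequence gives the claim.

(2) Take $a=\one_n$ in \eqref{eq:ses}. The middle term has $H^0=0$, so the connecting map onto $H^0(E[\theta_n^m])$ is surjective. By (1) and \eqref{eq:filter}, the terms of $P_n$ in degrees at most $-2$ contribute no homology in degree $-1$. Hence the differential $P_n^{-1}\to\one_n$ induces a surjection $H^0(E[\theta_n^mP_n^{-1}])\to H^0(E[\theta_n^m])$.

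Each summand of $P_n^{-1}$ has the form $\cup_\nu a'$, where $\cup_\nu$ is the cup at positions $\nu,\nu+1$. There is an adjunction $\mathrm{Hom}(\cup_\nu a',\one_n)\cong\mathrm{Hom}(a',\cap_\nu)$ whose counit is the saddle $e_\nu=\cup_\nu\cap_\nu\to\one_n$. So every morphism from this summand to $\one_n$ factors through that saddle.
\end{proof}

\begin{corollary}\label{cor:boxes}
Let $E$ have $r$ boxes, with even numbers $n_1,\dots,n_r$ of strands. Suppose that $\tp E[a_1,\dots,a_r]\le d(\tau(a_1),\dots,\tau(a_r))$ for all flat $a_i$, where $d$ is nondecreasing in each variable. For vectors $j$ with even entries $0\le j_i\le n_i$, put $d'(j)=d(j)-\frac12\sum m_ij_i^2$. Then
\[
\tp E[\theta_{n_1}^{m_1},\dots,\theta_{n_r}^{m_r}]\le\max_jd'(j).
\]
Suppose also that $d'(0)\le0$ and $d'(j)<0$ for $j\ne0$. Then for each $i$ with $n_i>0$, the group $H^0(E[\theta_{n_1}^{m_1},\dots,\theta_{n_r}^{m_r}])$ is spanned by the images of the saddles in the $i$th box.
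\end{corollary}

\begin{proof}
Apply Lemma \ref{lem:onebox} to the boxes one at a time, treating the $i$th box last. After each step, the new bound is nondecreasing in the remaining variables.
\end{proof}

\section{Skein lasagna modules and cabling}\label{sec:background}

\subsection{Skein lasagna modules}

We follow \cite{MWW} and \cite[Section 2]{RW}. Let $L\subset\partial W$ be a framed oriented link. A \emph{skein} consists of a finite union $B=\bigsqcup B_i$ of disjoint \emph{input balls} in the interior of $W$, and a properly embedded framed oriented surface $S\subset W\setminus\operatorname{int}B$ that meets $\partial W$ in $L$. Put
\[
Z(S)=\bigotimes_i\KhR(S\cap\partial B_i;R).
\]
This is an unordered tensor product, formed with the Koszul sign rule for the homological grading. A \emph{filling} is a skein together with a label $v\in Z(S)$.

The module $\skein(W;L;R)$ is the quotient of $\bigoplus_SZ(S)$ by two relations. The first is isotopy rel $\partial W$. The second is \emph{enclosure}. Suppose that $B$ lies in the interior of another disjoint union of balls $B'$, with $\partial B'$ transverse to $S$. Then $(S,v)$ is identified with $S\setminus\operatorname{int}B'$, labeled by the image of $v$ under the cobordism map of $S\cap B'$.

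If $v$ has bidegree $(h,q)$, the filling has tridegree $(h,q-\chi(S),[S])$. We omit $L$ when it is empty and $R$ when it is understood. We write $\skein^{\circ}(W;R)$ for the summand of $\skein(W;R)$ with $h=0$ and $\alpha=0$.

Orientation-preserving embeddings of $4$-manifolds and changes of coefficients induce maps that preserve $[\emptyset]$. We will use the following facts over a field $\F$.

\begin{enumerate}
\item[(F1)] We have $\skein(B^4;L)\cong\KhR(L)$, which is finite-dimensional \cite{MWW}.
\item[(F2)] Deleting an interior ball does not change the module. Disjoint union of fillings induces an isomorphism $\skein(W_1;L_1)\otimes\skein(W_2;L_2)\cong\skein(W_1\#W_2;L_1\sqcup L_2)$ \cite[Proposition 2.1, Theorem 1.4, Corollary 7.3]{MN}.
\item[(F3)] The spaces $\skein(S^1\times B^3)$ and $\skein(S^1\times S^3)$ are one-dimensional \cite[Theorem 1.5(a) and the discussion following it]{MWWh}. Both are spanned by $[\emptyset]$. Indeed, $S^1\times B^3$ embeds in $B^4$, and the first space surjects onto the second by general position.
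\end{enumerate}

\subsection{Cabling}

Let $J\subset S^3$ be a framed oriented link with components $J_i$. Let $J(k^+,k^-)$ be the cable with $k_i^+$ positively and $k_i^-$ negatively oriented parallel copies of $J_i$. Orientation-preserving braidings of these copies act on its homology.

Two adjacent, oppositely oriented copies of $J_i$ bound an annulus. Cutting across it gives a saddle cobordism
\begin{equation}\label{eq:saddle}
J(k^+,k^-)\sqcup U\longrightarrow J(k^++\epsilon_i,k^-+\epsilon_i),
\end{equation}
where $U$ is a split unknot and $\epsilon_i$ is the $i$th unit vector. Since $\KhR(U)=R[x]/(x^2)$, we may define $\psi_i^{0}(v)$ and $\psi_i^{1}(v)$ as the images of $v\otimes1$ and $v\otimes x$ under this cobordism. Different choices of the two adjacent copies differ by braidings.

\begin{theorem}[{\cite[Theorem 1.1]{MN}; see also \cite[Section 2]{RW}}]\label{thm:cable}
If $W$ is obtained from $B^4$ by attaching $2$-handles along $J$, then
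\[
\skein(W;R)\cong\Big(\bigoplus_{k^+,k^-}\KhR(J(k^+,k^-);R)\{-|k^+|-|k^-|\}\Big)\Big/\sim .
\]
Here $\{\cdot\}$ is a quantum shift, and $\sim$ is generated by $v\sim\sigma v$ for braidings $\sigma$, by $\psi_i^0(v)\sim0$, and by $\psi_i^1(v)\sim v$. The summand indexed by $(k^+,k^-)$ lies in the class $k^+-k^-$, and $1\in\KhR(\emptyset)$ corresponds to $[\emptyset]$.
\end{theorem}

The same formula holds for the Lee skein lasagna module over $\Q$, with Lee homology in place of $\KhR$ \cite[Section 2]{RW}. By the structure theorem of \cite[Section 4.1]{RW}, the Lee module has a basis $x_{\alpha_+,\alpha_-}$ indexed by $H_2(W)^2$. We only need that it is nonzero in homological degree $0$ and class $0$, where it contains $x_{0,0}$.

\section{Functionals on skein lasagna modules}\label{sec:functionals}

Call a linear functional on $\skein(W;\F)$ \emph{unital} if it sends $[\emptyset]$ to $1$.

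\subsection{Negatively framed handlebodies and their covers}

\begin{definition}
A \emph{surface diagram} $(\Sigma,D,m)$ consists of a compact connected oriented surface $\Sigma$ with nonempty boundary, a link diagram $D$ on $\Sigma$ with components $D_i$, and integers $m_i\ge0$. Add $m_i$ consecutive negative curls to each $D_i$, and regard the result as a blackboard-framed link in $\Sigma\times[0,1]\times\{1\}$. Let $W(\Sigma,D,m)$ be obtained from the $1$-handlebody $\Sigma\times[0,1]^2$ by attaching $2$-handles along this link. Define quadratic forms
\[
C(x)=\sum_{\text{crossings of }D}x_ix_{i'},\qquad Q(x)=C(x)-\sum_im_ix_i^2,
\]
where $D_i$ and $D_{i'}$ are the components meeting at the crossing, possibly with $i=i'$.
\end{definition}

\begin{definition}
A \emph{cancelling system} for $(\Sigma,D,m)$ consists of disjoint arcs $\eta_1,\dots,\eta_r$ that cut $\Sigma$ into a disk, and components $z_1,\dots,z_r$ of $D$. The arcs are required to be transverse to $D$ and to avoid its crossings. We also require that $z_\nu$ misses $\eta_\mu$ for $\mu\ne\nu$, and that it meets $\eta_\nu$ only once, at the first point of $D$ along $\eta_\nu$.
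\end{definition}

\begin{proposition}\label{prop:negative}
Suppose that $Q$ is negative definite and that $(\Sigma,D,m)$ has a cancelling system. Let $W=W(\Sigma,D,m)$. Then $\skein^\circ(W;R)$ is free of rank one on $[\emptyset]$.
\end{proposition}

\begin{proof}
\emph{Step 1: cancelling the $1$-handles.} For each $\nu$, slide all the other strands that cross $\eta_\nu$ over $z_\nu$. We use blackboard parallels of $z_\nu$, including its curls, and nested bands along $\eta_\nu$. The bands create no crossings, because $z_\nu$ is outermost. Afterwards only $z_\nu$ crosses $\eta_\nu$, and we erase it together with the corresponding $1$-handle \cite[Section 5.4]{GS}.

This presents $W$ as $B^4$ with $2$-handles attached along a blackboard-framed link $J$. Its components $J_i$ correspond to the components $D_i$ other than the $z_\nu$. The diagram of $J$ is that of $D$, with each $z_\nu$ cut open at $\eta_\nu$ and replaced by a bundle of parallel strands. There are $m_i$ curls on $D_i$, and the $\nu$th bundle carries $m_{z_\nu}$ cabled curls. Let $J'$ be obtained from $J$ by deleting the curls on the $D_i$, while keeping those on the bundles.

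For a vector $k$ of even integers $k_i\ge0$, write $J(k)=J(k/2,k/2)$, with alternating orientations on parallel strands. This diagram has writhe zero. Define $J'(k)$ in the same way. We write the variables of $C$ and $Q$ as $(j,l)$, where $j$ is indexed by the components of $J$ and $l$ by the $z_\nu$. All such vectors below have even nonnegative entries.

\emph{Step 2: the twists on the bundles.} In $J'(j)$, the $\nu$th bundle has an even number of strands and contains a box filled with $\theta^{m_{z_\nu}}$. Replace the contents of these boxes by flat tangles of through-degrees $l_\nu$. Pull their cups and caps back along the bundles to the two ends. The resulting diagram has exactly $C(j,l)$ crossings, so its complex lies in degrees at most $C(j,l)/2$. By Corollary \ref{cor:boxes}, the homology of $J'(j)$ lies in degrees at most
\[
d(j):=\tfrac12\max_l\Big(C(j,l)-\sum_\nu m_{z_\nu}l_\nu^2\Big).
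\]
The maximum, taken over all $l$, is attained because $Q$ is negative definite. The function $d$ is nondecreasing in each variable, because $C$ has nonnegative coefficients.

\emph{Step 3: the twists on the components.} The diagram $J(k)$ is obtained from $J'(k)$ by inserting $\theta_{k_i}^{m_i}$ in the cable of each component. Insert flat tangles $a_i$ instead. The result is the satellite of $J'$ whose patterns are the annular closures of the $a_i$. It is therefore framed isotopic to the union of split unknots with some $J'(j)$, where $j_i$ is even and $j_i\le\tau(a_i)$. So Corollary \ref{cor:boxes} applies with the function $d$. We have
\[
d'(j)=\tfrac12\max_lQ(j,l),
\]
which is zero for $j=0$ and negative otherwise. We conclude that
\begin{equation}\label{eq:topzero}
\KhR^{h}(J(k);\Z)=0\qquad\text{for }h>0 .
\end{equation}
Moreover, if $k_i>0$, then $\KhR^0(J(k);\Z)$ is spanned by the images of the saddles in the $i$th box. These are the cobordisms \eqref{eq:saddle}. Thus this group is spanned by the images of $\psi_i^0$ and $\psi_i^1$ and their translates under braidings. By Theorem \ref{thm:cable} and induction on $|k|$, the group $\skein^\circ(W;\Z)$ is generated by $[\emptyset]$.

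\emph{Step 4: the generator has infinite order.} By \eqref{eq:topzero} we have $\KhR^0(J(k);R)=\KhR^0(J(k);\Z)\otimes R$. Hence $\skein^\circ(W;R)=\skein^\circ(W;\Z)\otimes R$, and it remains to show that $\skein^\circ(W;\Q)\ne0$.

Let $\KhR_T$ be the graded deformation of $\KhR$ over $\Q[T]$ with $x^2=T$, which is functorial by \cite{ETW}. It is computed by bounded complexes of finitely generated free modules. These specialize to the complexes for $\KhR$ at $T=0$, and to those for Lee homology at $T=1$. By \eqref{eq:topzero} and the graded Nakayama lemma, $\KhR_T^h(J(k))=0$ for $h>0$. Both specializations therefore commute with taking homology in degree $0$.

Let $\mathcal M$ be the graded $\Q[T]$-module obtained from $\bigoplus_k\KhR_T^0(J(k))\{-|k|\}$ by imposing the relations of Theorem \ref{thm:cable}. Then $\mathcal M/T\mathcal M=\skein^\circ(W;\Q)$. Also, $\mathcal M/(T-1)\mathcal M$ is the part of the Lee module in homological degree $0$ and class $0$, so $\mathcal M\ne0$. By the graded Nakayama lemma, the spanning statement of Step 3 holds for $\KhR_T^0(J(k))$ as well. So $\mathcal M$ is a nonzero cyclic graded module, and $\mathcal M/T\mathcal M\ne0$.
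\end{proof}

\begin{proposition}\label{prop:covers}
Let $G$ be a finitely presented group. There is a $4$-manifold $N=W(\Sigma,D,m)$ with $\pi_1(N)=G$ and the following property. For every connected regular cover $\widetilde N\to N$ with finite deck group $\Gamma$, and every field $\F$, there is a $\Gamma$-invariant unital functional on $\skein(\widetilde N;\F)$.
\end{proposition}

\begin{proof}
Choose $\Sigma$ with fundamental group free on the generators of $G$, and choose $D$ so that its components represent the relators. Let $n_i$ be the number of passages of $D_i$ through crossings, so that a self-crossing counts twice. Choose $m_i>n_i/2$. Since $x_ix_{i'}\le(x_i^2+x_{i'}^2)/2$, any surface diagram satisfying these inequalities has $Q$ negative definite.

Each $D_i$ is null-homotopic in $N$, so it lifts to $|\Gamma|$ closed curves in the induced cover $\widetilde\Sigma$. Each lift has $n_i$ passages through crossings and $m_i$ curls. Thus $\widetilde N=W(\widetilde\Sigma,\widetilde D,\widetilde m)$, and the associated form $\widetilde Q$ is negative definite.

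Choose arcs $\eta_\nu$ in general position that cut $\widetilde\Sigma$ into a disk. Choose framed knots $z_\nu\subset\widetilde\Sigma\times[0,1]$ such that the projection of $z_\nu$ crosses $\eta_\nu$ once and misses the other arcs. By general position, the translates $gz_\nu$ for $g\in\Gamma$ are disjoint from each other and from the attaching link of $\widetilde N$. Lower the framing of every translate by the same integer $m_0$, and attach $2$-handles along all of them. This gives a manifold $W\supset\widetilde N$, to which the action of $\Gamma$ extends.

Push a finger of $z_\nu$ along $\eta_\nu$, over the other strands, until it is outermost. The resulting surface diagram for $W$ has a cancelling system. Its form $Q$ restricts to $\widetilde Q$ on the old variables. It depends on $m_0$ only through the term $-m_0\sum x_i^2$, where the sum is over the new variables. So $Q$ is negative definite for large $m_0$.

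By Proposition \ref{prop:negative}, $\skein^\circ(W;\F)=\F[\emptyset]$. The group $\Gamma$ preserves $h$, permutes the nonzero classes $\alpha$, and fixes $[\emptyset]$. Projection onto this summand is therefore a $\Gamma$-invariant unital functional. Pull it back to $\widetilde N$.
\end{proof}

\subsection{Gluing along circles with dual spheres}

In this subsection we work over a field $\F$. Put $O=S^1\times B^3$ and $M=\partial O$.

\begin{definition}
A \emph{gluing datum} in a connected $4$-manifold $X$ is a finite family of pairs of embeddings $\iota_i^+,\iota_i^-\colon O\to\operatorname{int}X$, all with disjoint images. The $\iota_i^+$ preserve orientation and the $\iota_i^-$ reverse it. Let $X^\iota$ be the oriented manifold obtained by deleting the interiors of the images and identifying $\iota_i^+(y)$ with $\iota_i^-(y)$ for $y\in M$.

A \emph{dual sphere} for a circle in $X$ is an embedded $3$-sphere in $\operatorname{int}X$ that meets it transversely in exactly one point.
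\end{definition}

\begin{proposition}\label{prop:trace}
Suppose that the core of each $\iota_i^\pm$ has a dual sphere in $X$. Then there is a linear map
\[
\tr\colon\skein(X^\iota;\F)\to\skein(X;\F),\qquad\tr[\emptyset]=[\emptyset].
\]
It commutes with every orientation-preserving diffeomorphism of $X$ that permutes the pairs $(\iota_i^+,\iota_i^-)$.
\end{proposition}

The dual sphere of one core is allowed to meet the other cores and the other spheres. This freedom is needed in Section \ref{sec:main}. That self-gluing corresponds to taking a trace is a general principle of skein theory \cite{Walker}; see \cite{MWWh,BKL} for lasagna modules. We obtain a space on which to take the trace from the universal construction of \cite{BHMV}.

For a link $L\subset M$, let $A(L)=\skein(O;L)$. Let $A'(L)$ be the module of $-O$ with the matching boundary link. Gluing fillings and using (F3) gives a pairing
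\[
\beta_L\colon A(L)\otimes A'(L)\to\skein(O\cup_M-O)=\skein(S^1\times S^3)=\F .
\]
Let $V(L)$ and $V'(L)$ be the quotients of $A(L)$ and $A'(L)$ by the left and right kernels of $\beta_L$.

\begin{lemma}\label{lem:finite}
The spaces $V(L)$ and $V'(L)$ are finite-dimensional.
\end{lemma}

\begin{proof}
Choose $y\in S^2$ such that $S^1\times\{y\}\subset M$ misses $L$. The complement in $O\cup_M-O$ of a small neighborhood of this circle is $S^1\times D^2\times[-1,1]$. Here $L$ lies at level $0$, and the lower and upper halves lie in $O$ and $-O$. Every filling of $(O;L)$ can be isotoped into the lower half, and every filling of $-O$ into the upper half.

By (F3), $\skein(S^1\times D^2\times[-1,1])$ has only one unital functional. So $\beta_L$ can also be computed by embedding this manifold in $B^3\times[-1,1]$, using an embedding $S^1\times D^2\subset B^3$. The value then depends only on the class of the first filling in $\skein(B^3\times[-1,0];L)$. By (F1), $\beta_L$ has finite rank.
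\end{proof}

\begin{lemma}\label{lem:kernel}
Let $O\subset\operatorname{int}X$ have a core with a dual sphere. Let $u\in A(L)$ lie in the left kernel of $\beta_L$. Then $u\cup\mathcal F=0$ in $\skein(X)$ for every filling $\mathcal F$ of $X\setminus\operatorname{int}O$ with matching boundary. The same holds for $-O$ and the right kernel.
\end{lemma}

\begin{proof}
After an isotopy, the dual sphere meets $O$ in one ball $\{\mathrm{pt}\}\times B^3$. A regular neighborhood of the union of $O$ and the sphere is then $O$ with a $3$-handle attached along $\{\mathrm{pt}\}\times S^2$. This is the complement in $O\cup_M-O$ of a ball in $-O$. Hence
\[
X=X'\#(O\cup_M-O),\qquad X\setminus\operatorname{int}O=X'\#(-O)
\]
for some $X'$. By (F2), the class of $\mathcal F$ is a sum $\sum_a f_a\otimes u_a'$ with $f_a\in\skein(X')$ and $u'_a\in A'(L)$. Therefore $u\cup\mathcal F=\sum_a\pm\beta_L(u,u_a')\,f_a\otimes[\emptyset]=0$. The other case is symmetric.
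\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:trace}]
By Lemma \ref{lem:finite}, $\beta_L$ exhibits $V(L)$ and $V'(L)$ as dual finite-dimensional graded vector spaces. Let $\kappa_L\in V(L)\otimes V'(L)$ be the corresponding copairing, with the Koszul rule in force. It has homological degree zero, and $\kappa_\emptyset=[\emptyset]\otimes[\emptyset]$.

Let $f$ be a filling of $M\times[0,1]$ from $L$ to $L'$. Gluing it on induces maps $A(L)\to A(L')$ and $A'(L')\to A'(L)$, which are adjoint with respect to $\beta$. They therefore descend to maps $f_*$ and $f^*$ on the quotients, and
\begin{equation}\label{eq:cyclic}
(f_*\otimes1)\,\kappa_L=(1\otimes f^*)\,\kappa_{L'}\quad\text{in }V(L')\otimes V'(L).
\end{equation}

Let $M_i\subset X^\iota$ be the image of $\iota_i^\pm(M)$, and choose disjoint bicollars $M_i\times[-1,1]$. Call a tuple $c=(c_i)$ in $(-1,1)$ \emph{regular} for a filling $\mathcal F$ if each $M_i\times\{c_i\}$ misses the input balls and is transverse to the surface. Let $L_i$ be the link of intersection. Cut along these hypersurfaces and rescale the collars. This gives a filling of the complement in $X$ of the sets $\iota_i^\pm(O)$.

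Completing this filling by elements of $A(L_i)$ and $A'(L_i)$ gives a multilinear map to $\skein(X)$. By Lemma \ref{lem:kernel}, applied to one variable at a time, this map factors through $\bigotimes_iV(L_i)\otimes V'(L_i)$. Define $\tr_c(\mathcal F)$ to be its value on $\bigotimes_i\kappa_{L_i}$.

This element does not depend on the regular tuple $c$. Indeed, when one coordinate changes, the two values agree by \eqref{eq:cyclic}, with $f$ the part of $\mathcal F$ between the two levels. We denote the common value by $\tr(\mathcal F)$.

Next let $\mathcal F_\sigma$, $\sigma\in[0,1]$, be an isotopy between two fillings that admit regular tuples. We may shrink the input balls, extending the surface by cylinders. This does not change $\tr(\mathcal F_0)$ or $\tr(\mathcal F_1)$, by the enclosure relation in $X$. Once the balls are small enough, Sard's theorem gives a regular tuple for every $\mathcal F_\sigma$. That tuple remains regular for nearby $\sigma$. The links $L_i$ then vary by isotopies, which extend over $O$ and $-O$ and carry the elements $\kappa_{L_i}$ along. So $\tr(\mathcal F_\sigma)$ is locally constant, and $\tr(\mathcal F_0)=\tr(\mathcal F_1)$.

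Every filling is isotopic to one that admits a regular tuple. Thus $\tr$ extends to an isotopy invariant of all fillings, linear in the labels. In an enclosure relation we may first isotope the larger balls off the $M_i$, and then the relation takes place in $X$. Hence $\tr$ is well defined on $\skein(X^\iota)$. It sends $[\emptyset]$ to $[\emptyset]$. Equivariance is clear on fillings for which $c=0$ is regular, and these span.
\end{proof}

\subsection{Descent along $p$-covers}

Lifting a filling to a cover raises its label to a tensor power, which is not a linear operation. In characteristic $p$ it becomes linear after applying an invariant functional, by the argument familiar from the construction of Steenrod powers.

\begin{proposition}\label{prop:descent}
Let $\widetilde W\to W$ be a regular cover whose deck group $\Gamma$ is a finite $p$-group. If $\skein(\widetilde W;\F_p)$ has a $\Gamma$-invariant unital functional $\lambda$, then $\skein(W;\F_p)$ has a unital functional.
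\end{proposition}

\begin{proof}
Let $S$ be a skein in $W$ with input balls $B$, and let $\widetilde S$ be its preimage. Choose a section $\sigma\colon B\to\widetilde W$. The input balls of $\widetilde S$ are $\bigsqcup_{g\in\Gamma}g\sigma(B)$, so $\sigma$ gives an identification
\[
Z(\widetilde S)\cong\bigotimes_{g\in\Gamma}Z(S).
\]
The deck group permutes the factors by left translation. For $v\in Z(S)$ of homological degree zero, put
\[
\mu(S,v)=\lambda[\widetilde S,v^{\otimes\Gamma}].
\]
Since $v$ has even degree, no ordering of $\Gamma$ is needed.

We first check that $\mu$ is linear in $v$. The expansion of $(v+v')^{\otimes\Gamma}$ has one term for each subset of $\Gamma$, and $\lambda$ is constant on $\Gamma$-orbits of terms. The only fixed subsets are $\emptyset$ and $\Gamma$. All other orbits have size divisible by $p$, so $\mu(S,v+v')=\mu(S,v)+\mu(S,v')$. An additive map of $\F_p$-vector spaces is linear.

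Next we check that $\mu$ does not depend on $\sigma$. By linearity we may take $v=\bigotimes v_i$ with each $v_i$ homogeneous. Change the lift of one ball $B_i$ by an element $a\in\Gamma$. Before and after this change, every lift of each ball $B_j$ is labeled by $v_j$. The two tensors therefore differ only by the Koszul sign of the permutation $g\mapsto ga$ of the copies of $v_i$. If $p$ is odd, this permutation has odd order, so the sign is $+1$. If $p=2$, signs do not matter.

An isotopy of $S$ lifts to an isotopy of $\widetilde S$ that carries the section along, so $\mu$ is invariant under isotopy. For an enclosure $B\subset B'$, choose a section over $B'$ and restrict it to $B$. The enclosure map upstairs is then the tensor power of the one downstairs, and the latter preserves homological degree. So $\mu$ respects enclosure. Extending $\mu$ by zero to the other homological degrees gives a functional on $\skein(W;\F_p)$, and $\mu[\emptyset]=\lambda[\emptyset]=1$.
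\end{proof}

\section{Undecidability using surgery on circles}\label{sec:main}

\subsection{Null-homotopic circles}

\begin{theorem}[\cite{SZ,RW}]\label{thm:vanishing}
If $W=W'\#E$, where $E$ is an $S^2$-bundle over $S^2$, then $\skein(W;R)=0$.
\end{theorem}

\begin{proof}
Both bundles contain an embedded sphere of positive self-intersection, so for $R=\Z$ this is a case of \cite[Theorem 1.4]{RW}. We recall the argument of Ren--Willis, in order to record that it applies over every field.

Let $J$ be the $+1$-framed unknot and put $\alpha=k^+-k^-$. Then $J(k^+,k^-)$ has writhe $\alpha^2$. Its mirror is represented by Legendrian parallel copies of the standard unknot, with $tb=-\alpha^2$. Ng's bound \cite{Ng} says that the integral homology $\Kh^{h,q}$ of a Legendrian link vanishes for $q-h<tb$. By \eqref{eq:conv} and the universal coefficient theorem, $\KhR^{h,q}(J(k^+,k^-);\F)=0$ for $h+q>0$.

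By Theorem \ref{thm:cable}, a homogeneous class of bidegree $(h,q)$ in $\skein(\CP^2;\F)$ has representatives of bidegree $(h,q+k^++k^-)$ in the homology of arbitrarily large cables. So $\skein(\CP^2;\F)=0$. On the other hand, $\skein(\overline{\CP^2};\F)\ne0$ by Proposition \ref{prop:negative}, applied to a circle with one negative curl in a disk. Since $E\#\overline{\CP^2}\cong\CP^2\#2\overline{\CP^2}$, the claim follows from (F2).
\end{proof}

\subsection{Circles that survive in a $p$-cover}

Homotopic circles in a $4$-manifold are isotopic. So the two possible surgeries on a circle depend only on its free homotopy class.

\begin{lemma}\label{lem:selfglue}
Let $\gamma$ be a circle in the interior of a connected $4$-manifold $X$, and let $t$ generate $\pi_1(S^1\times S^3)$. Surgery on $X\#(S^1\times S^3)$ along $[\gamma,t]$, with either framing, yields a manifold of the form $X^\iota$. Here $\iota$ consists of a single pair, whose images lie in a tubular neighborhood of $\gamma$ and whose cores are parallel to $\gamma$.
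\end{lemma}

\begin{proof}
Let $\Sigma_1$ be a genus one surface with one boundary component, with standard generating curves $a$ and $t$. The manifold
\[
X_1=\partial(\Sigma_1\times B^3)=(\Sigma_1\times S^2)\cup(\partial\Sigma_1\times B^3)
\]
is $(S^1\times S^3)\#(S^1\times S^3)$, and $a\times\{\mathrm{pt}\}$ is the core of the first summand. The exterior of this core is $O\#(S^1\times S^3)$. Replacing a tubular neighborhood of $\gamma$ by this exterior therefore produces $X\#(S^1\times S^3)$. In this manifold, the circle $\partial\Sigma_1\times\{0\}$ represents $[\gamma,t]$.

Surgery on that circle turns $X_1$ into one of the two $S^2$-bundles over the torus. Cut this bundle along the copy of $S^1\times S^2$ lying over a curve parallel to $a$. The result is $S^1\times(S^3\setminus\text{two balls})$, in which $a\times\{\mathrm{pt}\}$ is an $S^1$-fiber. Its exterior is $S^1\times(B^3\setminus\text{two balls})$. So the surgered manifold, cut along this hypersurface, is $X$ with two copies of $O$ parallel to $\gamma$ removed.
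\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:surgery}]
Take $N$ from Proposition \ref{prop:covers}. If $w=1$, the surgery circle is null-homotopic. Then $Y_w$ is the connected sum of $Y$ with an $S^2$-bundle over $S^2$ \cite[Section 5.2]{GS}, and (1) follows from Theorem \ref{thm:vanishing}.

For (2), let $\rho\colon G\to\Gamma$ be a surjection onto a finite $p$-group with $\rho(w)\ne1$. Put $X=N\#(S^1\times S^3)$, so that $\pi_1(X)=G*\langle s\rangle$. Attaching two $3$-handles to $Y$ gives $X\#(S^1\times S^3)$. By Lemma \ref{lem:selfglue}, $Y_w$ embeds in a manifold $X^\iota$, where the cores of $\iota^\pm$ are parallel to a circle $\gamma$ representing $wsw^{-1}s^{-1}$. It suffices to find a unital functional on $\skein(X^\iota;\F_p)$.

Let $\Lambda\subset X$ be the nonseparating sphere $\{\mathrm{pt}\}\times S^3$. We choose $\gamma$ to meet $\Lambda$ transversely in exactly two points, corresponding to the letters $s$ and $s^{-1}$. Extend $\rho$ by $\rho(s)=1$, and let $\widetilde X\to X$ be the associated cover. It is the connected sum of $\widetilde N$ with one copy of $S^1\times S^3$ for each $g\in\Gamma$. Let $\Lambda_g$ be the lift of $\Lambda$ in the $g$th copy.

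Let $\widetilde N_0$ be $\widetilde N$ with the $|\Gamma|$ connected sum balls removed. By (F2) and (F3), the equivariant inclusions of $\widetilde N_0$ into $\widetilde N$ and into $\widetilde X$ induce isomorphisms on skein lasagna modules. So Proposition \ref{prop:covers} gives a $\Gamma$-invariant unital functional $\lambda$ on $\skein(\widetilde X;\F_p)$.

Since $\rho(\gamma)=1$, a tubular neighborhood of $\gamma$ lifts to $|\Gamma|$ disjoint copies of itself. Hence $\iota$ lifts to a gluing datum $\widetilde\iota$ in $\widetilde X$, whose pairs are permuted by $\Gamma$. The induced map $\widetilde X^{\widetilde\iota}\to X^\iota$ is a regular cover with deck group $\Gamma$.

The lift of $\gamma$ that starts in the sheet $g$ meets the preimage of $\Lambda$ in two points, one on $\Lambda_{g\rho(w)}$ and one on $\Lambda_g$. These spheres are distinct, because $\rho(w)\ne1$. So $\Lambda_g$ is a dual sphere for this lift and for its parallel copies. By Proposition \ref{prop:trace}, $\lambda\circ\tr$ is a $\Gamma$-invariant unital functional on $\skein(\widetilde X^{\widetilde\iota};\F_p)$. Proposition \ref{prop:descent} now gives a unital functional on $\skein(X^\iota;\F_p)$.
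\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:family}]
Take $G$, $w_n$, $\cA$ and $\cB$ from Proposition \ref{prop:group}. Take $Y$ from Theorem \ref{thm:surgery}, and put $c_n=[[w_n,s],t]$. Part (1) follows from Theorem \ref{thm:surgery}(1).

Let $n\in\cB$. By Theorem \ref{thm:surgery}(2), $[\emptyset]\ne0$ in $\skein(Y_n;\F_p)$ for every prime $p$. If $[\emptyset]\in\skein(Y_n;\Z)$ had finite order, its image would vanish over $\F_p$ for any $p$ not dividing that order. So it has infinite order. The definition of the module commutes with flat extensions of coefficients. Hence $[\emptyset]$ is nonzero over $\Q$, and over every extension of $\Q$ or of $\F_p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix a Kirby diagram of $Y$. A Kirby diagram of $Y_n$ is obtained by adding a knot representing $c_n$, with any framing, together with a $0$-framed meridian of that knot \cite[Section 5.2]{GS}. This diagram can be computed from $n$. By Theorem \ref{thm:family}, each of the three questions has answer yes for $n\in\cA$ and no for $n\in\cB$. An algorithm for any one of them would give a recursive set containing $\cA$ and disjoint from $\cB$, which is impossible.
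\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:zfc}]
Theorem \ref{thm:family} is proved in ZFC, and ZFC verifies every halting computation. So ZFC proves $\skein(Y_n;\Q)=0$ for each $n\in\cA$, and refutes it for each $n\in\cB$. If ZFC were consistent and decided this statement for every $n$, then a search through all proofs would recursively separate $\cA$ from $\cB$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BN} D.~Bar-Natan, Khovanov's homology for tangles and cobordisms. \emph{Geom. Topol.} \textbf{9} (2005).

\bibitem{BHPW} A.~Beliakova, M.~Hogancamp, K.~Putyra, and S.~Wehrli, On the functoriality of $\mathfrak{sl}_2$ tangle homology. \emph{Algebr. Geom. Topol.} \textbf{23} (2023).

\bibitem{BKL} S.~Blackwell, V.~Krushkal, and Y.~Luo, Cornered skein lasagna theory. arXiv:2512.05861.

\bibitem{BHMV} C.~Blanchet, N.~Habegger, G.~Masbaum, and P.~Vogel, Topological quantum field theories derived from the Kauffman bracket. \emph{Topology} \textbf{34} (1995).

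\bibitem{BW} M.~Bridson and H.~Wilton, The triviality problem for profinite completions. \emph{Invent. Math.} \textbf{202} (2015).

\bibitem{CK} B.~Cooper and V.~Krushkal, Categorification of the Jones--Wenzl projectors. \emph{Quantum Topol.} \textbf{3} (2012).

\bibitem{DKLR} N.~Dunfield, M.~Kegel, S.~Y.~Li, and Q.~Ren, Uncomputable trisection invariants of 4-manifolds. arXiv:2608.27811.

\bibitem{ETW} M.~Ehrig, D.~Tubbenhauer, and P.~Wedrich, Functoriality of colored link homologies. \emph{Proc. Lond. Math. Soc.} \textbf{117} (2018).

\bibitem{GS} R.~Gompf and A.~Stipsicz, \emph{4-manifolds and Kirby calculus}. Grad. Stud. Math. 20, Amer. Math. Soc., 1999.

\bibitem{Hog} M.~Hogancamp, A polynomial action on colored $\mathfrak{sl}_2$ link homology. \emph{Quantum Topol.} \textbf{10} (2019).

\bibitem{Kha} O.~Kharlampovich, The universal theory of the class of finite nilpotent groups is undecidable. \emph{Mat. Zametki} \textbf{33} (1983).

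\bibitem{KM} S.~Krsti\'c and J.~McCool, Presenting $GL_n(k\langle T\rangle)$. \emph{J. Pure Appl. Algebra} \textbf{141} (1999).

\bibitem{MN} C.~Manolescu and I.~Neithalath, Skein lasagna modules for 2-handlebodies. \emph{J. Reine Angew. Math.} \textbf{788} (2022).

\bibitem{MOT} C.~Manolescu, P.~Ozsv\'ath, and D.~Thurston, Grid diagrams and Heegaard Floer invariants. arXiv:0910.0078.

\bibitem{MWWh} C.~Manolescu, K.~Walker, and P.~Wedrich, Skein lasagna modules and handle decompositions. \emph{Adv. Math.} \textbf{425} (2023).

\bibitem{Markov} A.~A.~Markov, The insolubility of the problem of homeomorphy. \emph{Dokl. Akad. Nauk SSSR} \textbf{121} (1958).

\bibitem{MS} I.~Montague and I.~Sullivan, Handle decompositions and the 1-dimensional inputs skein lasagna module. arXiv:2606.29452.

\bibitem{MWW} S.~Morrison, K.~Walker, and P.~Wedrich, Invariants of 4-manifolds from Khovanov--Rozansky link homology. \emph{Geom. Topol.} \textbf{26} (2022).

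\bibitem{Ng} L.~Ng, A Legendrian Thurston--Bennequin bound from Khovanov homology. \emph{Algebr. Geom. Topol.} \textbf{5} (2005).

\bibitem{Post} E.~Post, Recursive unsolvability of a problem of Thue. \emph{J. Symbolic Logic} \textbf{12} (1947).

\bibitem{RSWWZ} Q.~Ren, I.~Sullivan, P.~Wedrich, M.~Willis, and M.~Zhang, Khovanov skein lasagna modules with 1-dimensional inputs. arXiv:2510.05273.

\bibitem{RW} Q.~Ren and M.~Willis, Khovanov homology and exotic 4-manifolds. arXiv:2402.10452.

\bibitem{Rogers} H.~Rogers, \emph{Theory of recursive functions and effective computability}. McGraw-Hill, 1967.

\bibitem{RozS} L.~Rozansky, A categorification of the stable $SU(2)$ Witten--Reshetikhin--Turaev invariant of links in $S^2\times S^1$. arXiv:1011.1958.

\bibitem{RozP} L.~Rozansky, An infinite torus braid yields a categorified Jones--Wenzl projector. \emph{Fund. Math.} \textbf{225} (2014).

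\bibitem{Slo} A.~M.~Slobodskoi, Undecidability of the universal theory of finite groups. \emph{Algebra i Logika} \textbf{20} (1981).

\bibitem{SZ} I.~Sullivan and M.~Zhang, Kirby belts, categorified projectors, and the skein lasagna module of $S^2\times S^2$. arXiv:2402.01081.

\bibitem{Walker} K.~Walker, \emph{TQFTs}. Notes, 2006.

\bibitem{Wil} M.~Willis, Khovanov homology for links in $\#^r(S^2\times S^1)$. \emph{Michigan Math. J.} \textbf{70} (2021).

\end{thebibliography}

\end{document}
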